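\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}
\newtheorem{Exmp}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Interacting bosons on transient graphs]
{Bose--Einstein condensation of interacting bosons on transient graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pure hopping model with an on-site repulsion, that is the Bose--Hubbard model, on graphs of bounded degree. On a quasi-transitive graph we prove that, for any repulsion and any positive temperature, the gas condenses at high density if and only if the simple random walk is transient. The same criterion decides whether the quantum Heisenberg ferromagnet, of any spin, is magnetized at low temperature. The proof of order uses neither symmetry nor amenability of the graph. In particular the gas condenses on every network containing a subgraph of isoperimetric dimension greater than two, and it condenses on the comb $\bz^d\dashv\bz$ exactly when $d\geq3$.
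\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the relation between the geometry of an infinite network $X$ and the Bose--Einstein condensation (BEC) of interacting particles moving on it. We consider the Bose--Hubbard Hamiltonian
\begin{equation}\label{BH}
H_0=-\sum_{\{x,y\}\in EX}(a_x^*a_y+a_y^*a_x)+\frac U2\sum_x n_x(n_x-1)-\mu\sum_x n_x ,
\end{equation}
where $n_x=a_x^*a_x$. It is the standard model of an array of Josephson junctions, $U>0$ being the charging energy.

For $U=0$ this is the pure hopping model, studied on inhomogeneous networks in \cite{BCRSV,Ma,FGI,Fi}. Fidaleo, Guido and Isola \cite{FGI} showed that neither the volume growth nor the finiteness of the critical density decides whether a locally normal state with a condensate exists, and proposed transience of the one-particle Hamiltonian as the right criterion. Their analysis is one-particle spectral theory, which is no longer available when $U>0$.

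For interacting systems, recurrence of the simple random walk prevents the breaking of a continuous symmetry. This form of the Mermin--Wagner theorem is due to Cassi \cite{Ca} and to Merkl and Wagner \cite{MW}. For classical spins, results in the converse direction can be found in \cite{BCV,GS}. For quantum systems the traditional tool is reflection positivity, which gives BEC for half-filled hard-core bosons on $\bz^d$ \cite{DLS,ALSSY}, and needs a lattice with mirror symmetries. Very recently OpenAI proved BEC for dilute hard spheres in three dimensions \cite{O2}, and spontaneous magnetization for the quantum Heisenberg ferromagnet on $\bz^d$, $d\geq3$ \cite{O1}. Both proofs route paths or flows around random obstacles in a Euclidean geometry.

Our main result (Theorem \ref{main}) is the converse of the Mermin--Wagner theorem for two quantum models. On an infinite quasi-transitive graph, amenable or not, the following are equivalent:
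\begin{itemize}
\item the simple random walk is transient;
\item for every $U>0$ and every positive temperature, the gas \eqref{BH} condenses at high density;
\item for every spin, the quantum Heisenberg ferromagnet is magnetized at low temperature.
\end{itemize}
The ferromagnet of spin $\frac12$ is a gas of hard-core bosons with a nearest-neighbour attraction, so the third statement includes a case with no semiclassical parameter. It also covers hyperbolic lattices, for which order is predicted by spin-wave theory in \cite{HM}.

Quasi-transitivity only serves to turn transience into an isoperimetric inequality. We show that the ferromagnet orders on every graph of bounded degree and isoperimetric dimension greater than two (Theorem \ref{ferro}). For the Bose gas it is enough that \emph{some subgraph} satisfies a weaker condition, and on that subgraph the condensate fraction is close to one (Theorem \ref{bose}). The same theorem gives a macroscopically occupied mode for gauge invariant Gibbs states on finite graphs. As a consequence, the threshold $d\geq3$ found in \cite{FGI} for the combs $\bz^d\dashv\bz$ persists for $U>0$. On the other hand, transience of the adjacency operator turns out to be neither necessary nor sufficient once the particles interact (Example \ref{adj}).

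The method is the following. We apply a symmetry breaking field $h$ and twist its phase. By the Lee--Yang property, the second variation of the free energy is the Dirichlet form of an electrical network. Where $h$ is strong, this network dominates the given graph. The key estimate, Proposition \ref{key}, says that lowering $h$ at sites where the order parameter is almost saturated changes effective resistances only by a small power of $h$. Above dimension two this loss is affordable. Hence the field can be switched off while the resistance to the boundary stays bounded, and this in turn keeps the order parameter almost saturated.

The Lee--Yang property of quantum spins goes back to Asano \cite{As} and to Suzuki and Fisher \cite{SF}, and its link with negative dependence to \cite{BBL}. The use of stable polynomials to prove order, together with a bootstrap that starts from a fully pinned system, appears in \cite{O1}, and our continuity argument has the same outline. The estimates that close it are different: we use no loop representation and no random environment.

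\section{Geometrical preliminaries}

Throughout, $X=(VX,EX)$ is an infinite connected simple graph with degrees at most $D$. A set of vertices is identified with the subgraph it induces. For finite $\Lambda\subset X$, let $\partial\Lambda$ be the set of vertices of $\Lambda$ having a neighbour outside $\Lambda$. We orient the edges arbitrarily, and write $\nabla f(e)$ for the increment of a real function $f$ along $e$. Norms refer to counting measure.

The words \emph{recurrent} and \emph{transient}, applied to a graph, refer to the simple random walk. Thus $X$ is recurrent if and only if, for each $x$, the infimum of $\|\nabla f\|_2$ over finitely supported $f$ with $f(x)=1$ is zero. The graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on $VX$. This includes Cayley graphs and the periodic graphs of \cite{FGI}.

\begin{Dfn}
A graph is \emph{$(q,R)$-transient} if $\|f\|_\infty\leq R\|\nabla f\|_q$ for all finitely supported $f$. It has \emph{isoperimetric dimension at least $d$} if, for some $c>0$, at least $c|I|^{1-1/d}$ edges leave every finite set $I$.
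\end{Dfn}

For $q=2$ the first condition says that the Green function is bounded. We shall need it for some $q>2$, arbitrarily close to $2$. The following facts are known.

\begin{Prop}\label{geom}
$(i)$ If $X$ has isoperimetric dimension at least $d$, and $2<q<d$, there is $R_0$ such that $\|f\|_{q^*}\leq R_0\|\nabla f\|_q$ for finitely supported $f$, where $1/q^*=1/q-1/d$. In particular $X$ is $(q,R_0)$-transient.

$(ii)$ A transient quasi-transitive graph has isoperimetric dimension at least $3$.
\end{Prop}

\begin{proof}
$(i)$ The coarea formula gives $\|g\|_{d/(d-1)}\leq C\|\nabla g\|_1$. Take $g=|f|^{q^*(d-1)/d}$ and use H\"older's inequality.

$(ii)$ By the theorems of Gromov and Trofimov, the volume growth is either at most quadratic or at least cubic. In the first case the graph is recurrent, and in the second it satisfies the isoperimetric inequality of dimension $3$; see \cite[Section 5]{Wo}.
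\end{proof}

\section{Statistical mechanics of interacting bosons on graphs}

Let $\Lambda$ be a finite connected graph with degrees at most $D$. We treat two models together. The \emph{Bose gas} is given by \eqref{BH} on the Fock space over $\ell^2(\Lambda)$, with $U>0$. The \emph{ferromagnet} of spin $S=\ell/2$ is given on $\bigotimes_{x\in\Lambda}\mathbb C^{\ell+1}$ by
\[
H_0=-\frac1S\sum_{\{x,y\}\in E\Lambda}\mathbf S_x\cdot\mathbf S_y,\qquad
a_x:=\ell^{-1/2}S_x^-,\qquad n_x:=S^3_x+S,
\]
with $S^\pm=S^1\pm iS^2$. In both cases $H_0$ is the hopping term of \eqref{BH} plus a function of the $n_x$, and $[a_x,n_x]=a_x$. Given a Hamiltonian $H$ and $0<\beta<\infty$, we write
\[
Z=\Tr e^{-\beta H},\qquad \av{\cO}=Z^{-1}\Tr\cO e^{-\beta H},\qquad \cO(s)=e^{sH}\cO e^{-sH}.
\]

Our Hamiltonians are $H_0$ plus terms linear in $a_x,a_x^*$. For the Bose gas the repulsion is quadratic in the occupation numbers, and all other terms grow at most linearly. Hence the Dyson series of $Z$ in the occupation basis converges absolutely, even after inserting $\exp(c\sum_x n_x)$ with arbitrary $c$. Therefore traces with insertions of polynomials in $a_x,a_x^*$ and of $e^{ua_x^*}$ are entire functions of $u$ and of the coefficients of the linear terms, and cyclicity may be used.

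\begin{Lemma}\label{density}
For the Bose gas with $H=H_0-\sum_x(\zeta_xa_x^*+\bar\zeta_xa_x)$, put $\bar n=\max_x\av{n_x}$. Then, for every $x$,
\[
U\av{n_x^2}\leq(|\mu|+U+D)\,\bar n+\|\zeta\|_\infty\sqrt{\bar n}+\beta^{-1}.
\]
\end{Lemma}

\begin{proof}
In an eigenbasis of $H$, the inequality $e^{-s}\geq1-s$ gives $\beta\av{a_x^*[H,a_x]}\geq\av{a_x^*a_x}-\av{a_xa_x^*}=-1$. Insert
\begin{equation}\label{comm}
[H,a_x]=\sum_{y\sim x}a_y-Ua_x^*a_x^2+\mu a_x+\zeta_x
\end{equation}
and use the Schwarz inequality.
\end{proof}

\begin{Dfn}
Let $\Lambda_n\uparrow X$ be finite and connected, and let $\zeta^{(n)}$ be uniformly bounded fields supported on $\partial\Lambda_n$. An \emph{equilibrium state} is a limit point $\omega$ of the Gibbs states of $H_0-\sum_x(\zeta^{(n)}_xa_x^*+\bar\zeta^{(n)}_xa_x)$ on $\Lambda_n$. We say that the gas \emph{condenses}, or that the ferromagnet is \emph{magnetized}, if $\omega(a_x)\neq0$ for some equilibrium state $\omega$ and some $x$.
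\end{Dfn}

Lemma \ref{density} bounds $\bar n$, and then $\av{n_x^2}$, uniformly in the volume. So equilibrium states of the gas exist and are locally normal, and the expectations of $a_x$ and $a_x^*a_y$ converge along with the states. For the ferromagnet, equilibrium states are KMS states for the dynamics without field \cite[Section 6.2]{BR}.

\section{No condensation for recurrent graphs}

We include the usual Mermin--Wagner argument, cf.\ \cite{Ca,MW}.

\begin{Thm}\label{rec}
If $X$ is recurrent, every equilibrium state of either model satisfies $\omega(a_x)=0$ and $\lim_{y\to\infty}\omega(a_x^*a_y)=0$.
\end{Thm}

\begin{proof}
Let $f$ be finitely supported with $f(x)=1$, and $F=\sum_yf(y)n_y$. For large $n$, the operator $F$ commutes with the boundary term, and
\[
\av{[F,[H,F]]}=\sum_{\{y,y'\}\in EX}(f(y)-f(y'))^2\av{a_y^*a_{y'}+a_{y'}^*a_y}\leq C\|\nabla f\|_2^2 .
\]
Apply Bogoliubov's inequality $|\av{[F,\cO]}|^2\leq\frac\beta2\av{\cO\cO^*+\cO^*\cO}\av{[F,[H,F]]}$ to $\cO=a_x$, and to $\cO=a_x^*a_y$ with $f(y)=0$. In both cases $[F,\cO]=\pm\cO$. By the moment bounds, $|\omega(\cO)|\leq C\|\nabla f\|_2$ with $C$ independent of $f$ and $y$. By recurrence $\|\nabla f\|_2$ can be made arbitrarily small.
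\end{proof}

\section{Some results on stable polynomials}

From now on $\mu>0$. Set $\rho=\mu/U$ for the gas and $\rho=S/2$ for the ferromagnet, and let $\psi_x=a_x/\sqrt\rho$. For a nonzero \emph{field} $h\in[0,1]^\Lambda$ and nonzero complex numbers $z=(z_x^+,z_x^-)_{x\in\Lambda}$, we consider
\begin{equation}\label{Hz}
H=H_0-\rho\sum_xh_x\big(z_x^+\psi_x^*+\psi_x/z_x^-\big).
\end{equation}
The physical Hamiltonian corresponds to $z=\mathbf 1$. For the ferromagnet it is $H_0-\sum_xh_xS_x^1$.

A polynomial is \emph{stable} if it is zero, or has no zero with all variables in the open upper half-plane. Stability is preserved by limits, by real specialization, by differentiation, by substituting $v=\lambda u$ with $\lambda>0$, and by passing to the first order Taylor polynomial in one variable at a real point; see \cite{Wa}. We use three deeper results.
\begin{itemize}
\item[(S1)] Let $p\neq0$ be homogeneous and stable with nonnegative coefficients. The component of $\{p\neq0\}$ in real space which contains the positive orthant is a convex cone, and $p$ is hyperbolic with respect to each of its points \cite{Ga}.
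\item[(S2)] If $p_0+up_1+vp_2+uvp_{12}$ is real and stable, where the $p_i$ depend on other variables, then $p_1p_2\geq p_0p_{12}$ at all real points \cite{Br}.
\item[(S3)] A real form $p(x,u,\sigma)$ which is hyperbolic with respect to $(1,0,0)$ equals $p(1,0,0)\det(x+uE+\sigma F)$ for some real symmetric matrices $E,F$ \cite{HV,LPR}.
\end{itemize}

Let $\cS$ be the class of functions of $z$ and of finitely many auxiliary variables which are locally uniform limits of quotients $p/p'$. Here $p$ is a homogeneous stable polynomial with nonnegative coefficients, and $p'$ is a monomial in $z$. We call an auxiliary variable \emph{affine} if the approximating polynomials have degree at most one in it. For the ferromagnet, put
\[
\mathcal C_x(u,v)=\ell^{-1}\big(S_x^-+un_x+v(\ell-n_x)+uvS_x^+\big).
\]
The next result is a form of the Lee--Yang theorem of \cite{As,SF}.

\begin{Prop}\label{LY}
Let $\cO_1,\cO_2$ be products of operators $e^{ua_x^*}$, $1+ua_x^*$, $v+a_x$ and, for the ferromagnet, $\mathcal C_x(u,v)$, each factor having its own variables. Then $Z\av{\cO_1\cO_2}\in\cS$, and the variables not occurring in an exponential are affine. For the ferromagnet the same holds for $Z\av{\cO_1(s)\cO_2}$, $0\leq s\leq\beta$, and also when a real linear combination of the $n_x$ is added to $H$.
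\end{Prop}

\begin{proof}
Call an operator $T$ on finitely many qubits \emph{admissible} if its symbol $\sum_{\eta,\eta'}\av{\eta|T|\eta'}\xi^\eta\chi^{\eta'}$ is zero, or has no zero when all variables, including the parameters in $T$, have positive real part. If $p_0+\xi p_1+\chi p_2+\xi\chi p_{12}$ has this property, so does $p_0+p_{12}$, by \cite[Proposition 2.2]{LS} and Hurwitz's theorem. Hence admissibility is preserved by products and traces. It is also preserved by tensor products and limits.

On one qubit, with lowering operator $b$ and $n=b^*b$, the operators
\[
e^{cn}\ (c\in\mathbb R),\qquad e^{ub^*},\qquad e^{ub},\qquad b+un+v(1-n)+uvb^*
\]
have symbols $1+e^c\xi\chi$, $1+\xi(\chi+u)$, $1+(\xi+u)\chi$ and $(1+u\xi)(v+\chi)$. So they are admissible. On two qubits consider
\[
\exp\big(J(b_1^*b_2+b_2^*b_1)-V(n_1-\tfrac12)(n_2-\tfrac12)\big),\qquad |V|\leq2J.
\]
After $\chi_i\mapsto1/\chi_i$, its symbol is a nonvanishing multiple of
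\[
e^{-V/2}(\xi_1\xi_2+\chi_1\chi_2)+\cosh J\,(\xi_1\chi_2+\xi_2\chi_1)+\sinh J\,(\xi_1\chi_1+\xi_2\chi_2).
\]
The three coefficients satisfy the triangle inequalities, so this quadratic form has exactly one positive eigenvalue. By \cite[Theorem 5.3]{COSW} the operator is admissible. The case $V=-2J$ covers $e^{-J(1-\mathcal T_{12})}$, where $\mathcal T_{12}$ is the swap. By Trotter's formula and the limit $J\to\infty$, the projection onto the symmetric subspace of $\ell$ qubits is admissible.

Realize each spin on such a subspace. Then $e^{ua_x^*}$ and $e^{ua_x}$ are products of one-qubit operators, $1+ua_x^*$ and $1+ua_x$ are their Taylor polynomials, and $v+a_x=v(1+a_x/v)$. Moreover $\mathcal C_x$ is the compression of the last one-qubit operator above. Trotter's formula now approximates the trace by Laurent polynomials with nonnegative coefficients, which vanish identically or have no zeros in the product of right half-planes. Conjugation by $\lambda^{\sum n_x}$ shows that they are homogeneous. So the right half-plane may be replaced by the upper one. This settles the ferromagnet.

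For the gas, replace $a_x$ by $\ell^{-1/2}S_x^-$. On the symmetric subspace of the qubits at $x$, the repulsion equals $U\sum_{i<j}(n_in_j+1-\mathcal T_{ij})$. Up to one-qubit terms, each summand has $J=U$ and $V=-U$. So the previous argument applies. As $\ell\to\infty$, the matrix elements of $\ell^{-1/2}S_x^-$ increase to those of $a_x$, and the Dyson series converge by domination.
\end{proof}

\begin{Lemma}\label{ray}
Suppose that $Z\cdot(A+uB+v+uvC)\in\cS$ with $u,v$ affine, where $Z,A,B,C$ are functions of $z$ which are positive on the positive orthant. Put $\Delta=B-AC$. The following hold on that orthant.

$(i)$ The functions $A$, $1/C$, $B/C$ and, for each $\lambda>0$,
\[
g_\lambda=\frac{2A}{\lambda+B+\sqrt{(\lambda+B)^2-4\lambda AC}}
\]
are concave, nondecreasing and homogeneous of degree one.

$(ii)$ We have $\Delta\geq0$ and $(\partial\Delta)^2\leq4\Delta\,|\partial A|\,|\partial C|$, where $\partial$ is the derivative in any one of the variables $z_x^\pm$.
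\end{Lemma}

\begin{proof}
It suffices to treat an approximating polynomial, $Z$ being its coefficient of $v$.

$(i)$ The four functions are minus the largest roots of $A+v$, $1+uC$, $B+vC$ and $A+(\lambda+B)u+\lambda Cu^2$. Multiplied by $Z$, these are homogeneous and stable. Over the orthant, the region above the largest root is the cone in (S1). It is convex and invariant under positive translations.

$(ii)$ The first order Taylor polynomial in the increment $w$ of the chosen variable is $(Z+w\partial Z)(\Psi+w'\partial\Psi)$, where $\Psi=A+uB+v+uvC$ and $w'=wZ/(Z+w\partial Z)$. By (S2),
\[
\Delta+w'\partial\Delta-w'^2\,\partial A\,\partial C\geq0
\]
for a dense set of real $w'$. Take the discriminant.
\end{proof}

\begin{Lemma}\label{lax}
Let $\Phi(u,z)\in\cS$ with $\Phi(0,\mathbf 1)>0$. Put $r=\partial_u\log\Phi$ and $k=-\partial_u^2\log\Phi$ at $u=0$. Let primes denote derivatives at $\sigma=0$ along a real line $z=\mathbf 1+\sigma f$. Then $k\geq0$ and $k''\leq3\sqrt k\,r''$ at $z=\mathbf 1$.
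\end{Lemma}

\begin{proof}
We may assume that $\Phi$ is an approximating polynomial, since a monomial in $z$ does not affect $r$ or $k$. The point $(0,\mathbf 1)$ lies in the cone of (S1). By (S3), $\Phi(u,\mathbf 1+\sigma f)$ is a multiple of $\det(1+uE+\sigma F)$. As $\Phi(u,\mathbf 1)$ has no positive root, $E\geq0$. Along the line,
\[
r=\Tr\,(1+\sigma F)^{-1}E,\qquad k=\Tr\big((1+\sigma F)^{-1}E\big)^2 .
\]
At $\sigma=0$ this gives $k=\Tr E^2\geq\|E\|^2$ and $r''=2\Tr FEF$. It also gives $k''=4\Tr FE^2F+2\Tr FEFE\leq6\|E\|\Tr FEF$.
\end{proof}

\section{The conductance network}

For the gas we henceforth assume, with a constant $K\geq D+3$ to be chosen, that
\begin{equation}\label{regime}
\mu\geq K,\qquad \rho\geq K(U+\beta^{-1}).
\end{equation}
Then $\rho^2\geq K\mu\geq K^2$. If $\bar n\geq\rho$, Lemma \ref{density} with $\|\zeta\|_\infty\leq\sqrt\rho$ gives $\bar n\leq\rho+1+(D+1)/U+1/(\beta\mu)$. So, at $z=\mathbf 1$,
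\begin{equation}\label{upper}
\av{\psi_x^*\psi_x}\leq1+(D+3)/K\leq2 .
\end{equation}

Transposition in the occupation basis exchanges the coefficients of $\psi_x$ and $\psi_x^*$ in \eqref{Hz}, and fixes $n_x$. For the ferromagnet, the rotation by $\pi$ about the first axis makes the same exchange, and sends $n_x$ to $\ell-n_x$. In this model therefore $\av{n_x}=S$ for all $z>0$. As $S^+_xS^-_x\leq\ell n_x$, we again have $\av{\psi_x^*\psi_x}\leq2$ at $z=\mathbf 1$.

Define the functions of $z$
\[
m_x^+=\av{\psi_x},\qquad m_x^-=\av{\psi_x^*},\qquad \Delta_s(x,y)=\av{\psi_x^*(s)\psi_y}-m_x^-m_y^+,
\]
with $s=0$ for the gas. Let $N_x=\av{\psi_x^*\psi_x}$ for the gas and $N_x=1$ for the ferromagnet. By Proposition \ref{LY}, Lemma \ref{ray} applies to
\begin{gather}
m_y^++u\av{\psi_x^*(s)\psi_y}+v+uv\,m_x^-,\label{pol1}\\
m_x^++uN_x+v+uv\,m_x^-.\label{pol2}
\end{gather}
Indeed \eqref{pol2} is a case of \eqref{pol1} for the gas, and is $2\av{\mathcal C_x(u,v)}$ for the ferromagnet. The coefficients are positive because $\Lambda$ is connected and $h\neq0$.

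A \emph{tilt} $t\in\mathbb R^\Lambda$ is the choice $z_x^+=z_x^-=e^{t_x}$. By transposition, $m_x^-(t)=m_x^+(-t)$ and $N_x$ is even in $t$. Let $m_x$ be the common value of $m_x^\pm$ at $t=0$, and set
\[
P(x,y)=\partial_{t_y}\log m_x^+\big|_{t=0},\qquad
\alpha_x(f)=\frac{d^2}{d\sigma^2}\log m_x^+(\sigma f)\Big|_{\sigma=0}.
\]
By Lemma \ref{ray}$(i)$, $P$ is a stochastic matrix, and $\alpha_x(f)$ is unchanged when a constant is added to $f$. Clearly $P(x,y)=0$ if $h_y=0$. We let $V_x(f)$ be the variance of $f$ under $P(x,\cdot)$, and
\[
w_x=h_xm_x,\qquad c(x,y)=w_xP(x,y),\qquad \cE_h(f)=\frac12\sum_{x,y}c(x,y)(f(x)-f(y))^2 .
\]
Unless stated otherwise, all quantities are evaluated at $z=\mathbf 1$.

\begin{Lemma}\label{net}
$(i)$ The conductances $c(x,y)$ are symmetric, $|\alpha_x(f)|\leq V_x(f)$, and
\begin{equation}\label{flow}
\partial_{h_x}\cE_h(f)=m_x\big[(f(x)-Pf(x))^2+\alpha_x(f)\big].
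\end{equation}

$(ii)$ We have $|h_y\partial_{h_y}\log m_x|\leq P(x,y)$. For the ferromagnet, also $|h_y\partial_{h_y}m_x|\leq\sqrt{1-m_x^2}\,P(x,y)$.

$(iii)$ We have $\Delta_s\geq0$. If $\partial$ is $\partial_{t_y}$ or $h_y\partial_{h_y}$, then
\[
|\partial\Delta_s(x,x')|\leq2\sqrt{\Delta_s(x,x')\,m_xP(x,y)\,m_{x'}P(x',y)} .
\]
\end{Lemma}

\begin{proof}
$(i)$ We have
\[
\partial_{t_x}\log Z=\beta\rho h_x(e^{t_x}m_x^--e^{-t_x}m_x^+),\qquad
\partial_{h_x}\log Z=\beta\rho(e^{t_x}m_x^-+e^{-t_x}m_x^+).
\]
By the first identity, the Hessian of $\log Z$ at $t=0$ is $2\beta\rho\,w_x(\delta_{xy}-P(x,y))$. So $c$ is symmetric and the Hessian form is $2\beta\rho\,\cE_h$. The Hessian of the second identity is \eqref{flow}.

Assume now, as we may, that $Pf(x)=0$. Along the line $z^+=z^-=1+\sigma f$ we have $t=\sigma f-\sigma^2f^2/2+O(\sigma^3)$. Hence
\begin{equation}\label{line}
(m_x^\pm)'=N_x'=0,\qquad (m_x^\pm)''=m_x\big(\alpha_x(f)\mp V_x(f)\big).
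\end{equation}
The concavity of $m_x^+$ and $1/m_x^-$ gives $|\alpha_x|\leq V_x$.

$(ii)$, $(iii)$ Write $\partial_\pm=\partial/\partial z_y^\pm$. Then $\partial_{t_y}=\partial_++\partial_-$ and $h_y\partial_{h_y}=\partial_+-\partial_-$. By monotonicity, $|\partial_+m_x^\pm|+|\partial_-m_x^\pm|=m_xP(x,y)$. This gives the first claim. The others follow from Lemma \ref{ray}$(ii)$, applied to \eqref{pol2} and \eqref{pol1}, and the Schwarz inequality.
\end{proof}

Conservation of particles links $P$ to the edges of the graph.

\begin{Lemma}\label{harnack}
Let $C_0=8+16D$. If $m_x\geq\frac12$ then, for every $y$,
\[
h_x\delta_{xy}+\sum_{x'\sim x}m_{x'}P(x',y)\leq C_0P(x,y).
\]
Consequently, if $x\sim y$ and $m_x,m_y\geq\frac12$, then $c(x,y)\geq c_0h_xh_y$ with $c_0=1/(4C_0^2)$.
\end{Lemma}

\begin{proof}
Let $\gamma_{xx'}=\av{\psi_x^*\psi_{x'}}$. For any tilt, $\av{[H,n_x]}=0$ reads
\[
h_x(e^{t_x}m_x^--e^{-t_x}m_x^+)+\sum_{x'\sim x}(\gamma_{xx'}-\gamma_{x'x})=0 .
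\]
Since $\gamma_{x'x}(t)=\gamma_{xx'}(-t)$, differentiation gives $w_x\delta_{xy}+\sum_{x'\sim x}\partial_{t_y}\gamma_{xx'}=w_xP(x,y)$. By Lemma \ref{net}$(iii)$,
\[
\partial_{t_y}\Delta_0(x,x')\geq-\tfrac12m_xm_{x'}P(x',y)-2\Delta_0(x,x')P(x,y).
\]
Adding $\partial_{t_y}(m_x^-m_{x'}^+)=m_xm_{x'}(P(x',y)-P(x,y))$, we get
\[
\partial_{t_y}\gamma_{xx'}\geq\tfrac12m_xm_{x'}P(x',y)-2\gamma_{xx'}P(x,y).
\]
The first claim follows from $w_x,\gamma_{xx'}\leq2$. It implies $P(y,y)\geq h_y/C_0$ and $P(x,y)\geq m_yP(y,y)/C_0$, which give the second.
\end{proof}

We now prove the key estimate. It improves $\alpha_x\leq V_x$ at sites where the order parameter is almost saturated.

\begin{Prop}\label{key}
There is $C=C(D)\geq3$ with the following property. Let $0<\delta\leq\frac12$ and $m_x\geq1-\delta$, and for the gas let $K\geq(D+3)/\delta$. Then
\[
\alpha_x(f)\leq\eps V_x(f)\quad\text{for all }f,\qquad\text{where }\eps:=C\sqrt\delta .
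\]
\end{Prop}

\begin{proof}
We drop the index $x$, assume $Pf(x)=0$, and differentiate along $z^\pm=1+\sigma f$ using \eqref{line}. Put $\eta=N''/N$. Apply Lemma \ref{ray}$(i)$ to \eqref{pol2}, with $\lambda$ equal to the value of $N$ at $\sigma=0$. We have
\[
g_\lambda=\frac{2m^+}{(\lambda+N)(1+\Theta)},\qquad \Theta=\Big(1-\frac{4\lambda m^+m^-}{(\lambda+N)^2}\Big)^{1/2}.
\]
At $\sigma=0$, $\Theta^2=1-m^2/N$. This is positive because the Gibbs state is faithful, and it is at most $3\delta$ because $N\leq1+\delta$. Moreover $\Theta'=0$ and $\Theta''=-(1-\Theta^2)(\alpha-\eta/2)/\Theta$. Hence $g_\lambda''/g_\lambda=(\alpha-\eta/2)/\Theta-V$, and concavity gives
\begin{equation}\label{half}
\alpha\leq\eta/2+\sqrt{3\delta}\,V .
\end{equation}
For the ferromagnet $\eta=0$, and we are done.

For the gas, apply Lemma \ref{lax} to $Z\av{e^{u\psi^*}\psi}$. Then $r=N/m^+$ and $r^2-k=\av{\psi^{*2}\psi}/m^+$. Since $U\rho=\mu$, the identity $\av{[H,\psi^*]}=0$ becomes
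\begin{equation}\label{eom}
r^2-k=\frac{m^-}{m^+}+\frac{J}{\mu m^+},\qquad J:=\frac{h_x}{z_x^-}+\sum_{y\sim x}m_y^- .
\end{equation}
At $\sigma=0$ it gives $r^2-k\geq1$. Thus $r\geq1$ and $k/r^2\leq1-m^2/N^2\leq4\delta$.

We differentiate \eqref{eom} twice. We have $r'=0$ and $r''=r(\eta-\alpha+V)$. The concavity of $N/m^-$ means $\eta-\alpha\leq V$, so $r''\leq2rV$. By Lemma \ref{lax},
\[
(r^2-k)''\geq2r^2(\eta-\alpha+V)-6\sqrt k\,rV .
\]
On the other side, $(m_y^-)''=m_y\big(\alpha_y(f)+P(f^2)(y)+Pf(y)^2\big)\leq2m_yP(f^2)(y)$. Also $(h_x/z_x^-)''=2h_xf(x)^2$. So $J''\leq2C_0V$ by Lemma \ref{harnack}. The second derivative of the right side of \eqref{eom} is therefore
\[
2V+\frac{J(V-\alpha)+J''}{\mu m}\leq2V(r^2-k)+\frac{4C_0V}{\mu}.
\]
Comparing the two bounds, we get $\eta-\alpha\leq(6\sqrt\delta+2C_0/\mu)V$. By \eqref{half}, $\alpha\leq\eta-\alpha+2\sqrt{3\delta}\,V$. Since $\mu\geq1/\delta$, the claim follows.
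\end{proof}

For the gas, a small field at one site is enough to saturate that site.

\begin{Lemma}\label{local}
Let $\kappa,\delta>0$. If $K$ is large enough, depending only on $D,\kappa,\delta$, then $h_x\geq\kappa$ implies $m_x\geq1-\delta$ for the gas.
\end{Lemma}

\begin{proof}
Drop the index $x$. Put $Y=(\psi-\psi^*)/2i$ and $\chi=\int_0^\beta\av{Y(s)Y}\,ds$. Differentiating $m^+-m^-$ in $t_x$ gives $\chi=mP(x,x)/(2\rho h_x)\leq1/(\rho\kappa)$. Lemma \ref{lax}, applied to $Z\av{e^{u\psi^*}}$, gives $\av{\psi^2}=\av{\psi^{*2}}\leq m^2\leq N$. From \eqref{comm},
\[
0\leq\av{[Y,[H,Y]]}=U\big(N+\tfrac12\av{\psi^2}-\tfrac12\big)\leq3U .
\]
In particular $N\geq\frac13$. Now use the Falk--Bruch inequality in the form $\av{Y^2}\leq\chi/\beta+\frac12(\chi\av{[Y,[H,Y]]})^{1/2}$, see \cite{DLS}. By \eqref{regime},
\[
\tfrac12(N-m^2)\leq\av{Y^2}\leq\frac1{K\kappa}+\frac1{\sqrt{K\kappa}} .
\]
Finally $m\leq N$, since \eqref{eom} gives $r\geq1$ without any assumption on $m$. Thus $m(1-m)\leq o(1)$ and $m^2\geq\frac13-o(1)$ as $K\to\infty$.
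\end{proof}

\section{Switching off the field}\label{off}

Fix sets $\emptyset\neq O\subset W\subset\Lambda$ such that each vertex of $W$ is joined to $O$ by a path in $W$. For $0\leq\vartheta\leq1$ let
\[
\cH_\vartheta=\{h:\ h=1\text{ on }O,\quad \vartheta\leq h\leq1\text{ on }W,\quad h=0\text{ off }W\}.
\]
In this section $\vartheta>0$ and $0<\delta\leq\frac12$, for the gas $K\geq(D+3)/\delta$, and we assume
\begin{equation}\label{good}
m_x\geq1-\delta\qquad\text{for all }x\in W,\ h\in\cH_\vartheta .
\end{equation}
So Proposition \ref{key} applies at every site of $W$. Functions $f$ are defined on $W$ and vanish on $O$, and $\nabla f$ refers to the edges of $W$. By Lemma \ref{harnack}, $\cE_h$ is positive definite on such functions.

Let $q>2$, $R>0$ and $M\in\mathbb N$. Consider a nonempty set $I\subset W\setminus O$ with $|I|\leq M$, and suppose that $\nu=M^{-1}1_I$ satisfies
\begin{equation}\label{source}
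\nu(f):=\sum_x\nu_xf(x)\leq R\|\nabla f\|_q\qquad\text{for all }f .
\end{equation}
The effective resistance from $\nu$ to $O$ is
\[
\cR_h=\sup_{f\neq0}\frac{\nu(f)^2}{\cE_h(f)}=\max_f\big(2\nu(f)-\cE_h(f)\big).
\]
We call the maximizer of the last expression the \emph{potential}. It satisfies
\begin{equation}\label{pot}
f=Pf+\nu/w\ \text{ on }W\setminus O,\qquad \nu(f)=\cR_h,\qquad \partial_{h_y}\cR_h=-(\partial_{h_y}\cE_h)(f),
\end{equation}
and $0\leq f\leq\max_If$ by the maximum principle.

\begin{Prop}\label{res}
There is $\delta_0=\delta_0(D,q,R,M)>0$ such that, if $\delta\leq\delta_0$, then $\cR_h\leq4R^2/c_0$ for every $h\in\cH_\vartheta$ with $h=1$ on $I$.
\end{Prop}

\begin{proof}
Let $p<2$ be the exponent conjugate to $q$. By \eqref{source} and the Hahn--Banach theorem, there is a function $\varphi$ on the edges of $W$ with $\|\varphi\|_p\leq1$ and $\nu(f)=R\sum_e\varphi(e)\nabla f(e)$. We raise the field on the support of $\varphi$, and then lower it, starting where $\varphi$ is small. For $\lambda>0$ put
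\[
u(y)=\max_{e\ni y}|\varphi(e)|,\qquad h^\lambda_y=\max\big\{h_y,\min\{1,u(y)^2/\lambda^2\}\big\},
\]
where $\varphi$ is extended by zero. Then $h^\lambda\in\cH_\vartheta$. For $j\in\bz$ let
\begin{gather*}
E_j=\{e:|\varphi(e)|\geq2^{-j}\},\qquad W_j=O\cup I\cup\{u\geq2^{-j}\},\qquad
\sigma_j=\sum_{E_{j+1}\setminus E_j}\varphi^2,\\
\cD_j(f)=c_0\sum_{e\in E_j}\nabla f(e)^2,\qquad L_j(f)=\sum_{e\notin E_j}\varphi(e)\nabla f(e).
\end{gather*}
Both $\cD_j(f)$ and $L_j(f)=\nu(f)/R-\sum_{E_j}\varphi\nabla f$ depend only on the restriction of $f$ to $W_j$. For $\lambda\leq2^{-j}$ we have $h^\lambda=1$ on $W_j$, so $c\geq c_0$ on $E_j$. Hence, in the field $h^\lambda$,
\begin{equation}\label{reserve}
\sum_{y\in W\setminus W_j}w_yV_y(f)\leq\sum_{y\in W\setminus W_j}\sum_{x}c(y,x)(f(y)-f(x))^2\leq2(\cE_{h^\lambda}-\cD_j)(f).
\end{equation}

Write $\cE^{(j)}$ for $\cE_{h^\lambda}$ at $\lambda=2^{-j}$. We prove by downward induction that
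\begin{equation}\label{claim}
L_j(f)^2\leq b_j\,(\cE^{(j)}-\cD_j)(f),\qquad b_j:=c_0^{-1}\sum_{i\geq j}2^{4\eps(i-j+1)}\sigma_i .
\end{equation}
For large $j$ both sides vanish. If \eqref{claim} holds for $j+1$, the Schwarz inequality gives
\begin{equation}\label{step}
L_j(f)^2\leq(b_{j+1}+\sigma_j/c_0)\,(\cE^{(j+1)}-\cD_j)(f).
\end{equation}
Fix the values of $f$ on $W_j$. For $2^{-j-1}\leq\lambda\leq2^{-j}$, let $F(\lambda)$ be the minimum of $\cE_{h^\lambda}-\cD_j$ over the remaining values. The minimizer $f_\lambda$ satisfies $f_\lambda=Pf_\lambda$ on $W\setminus W_j$. The field varies only on that set, and $-2h^\lambda\leq\lambda\partial_\lambda h^\lambda\leq0$. By \eqref{flow}, Proposition \ref{key} and \eqref{reserve}, for all but finitely many $\lambda$,
\[
\lambda F'(\lambda)=\sum_{y\in W\setminus W_j}\lambda\partial_\lambda h^\lambda_y\;m_y\alpha_y(f_\lambda)\geq-2\eps\sum_{y\in W\setminus W_j}w_yV_y(f_\lambda)\geq-4\eps F(\lambda).
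\]
Thus $F(2^{-j-1})\leq2^{4\eps}F(2^{-j})$. Applying \eqref{step} to the minimizer at $\lambda=2^{-j-1}$, we obtain \eqref{claim} for $j$.

For $k\geq1$ the set $E_{-k}$ is empty, so the resistance in the field $h^{2^k}$ is at most $R^2b_{-k}$. On $E_{i+1}\setminus E_i$ we have $2^i\leq1/|\varphi|$. Hence, if $4\eps\leq2-p$,
\[
b_{-k}\leq c_0^{-1}2^{4\eps(k+1)}\sum_e|\varphi(e)|^{2-4\eps}\leq c_0^{-1}2^{4\eps(k+1)} .
\]
It remains to remove $h^{2^k}-h$. This field vanishes on $I\cup O$, and its sum is at most $4^{-k}\sum u^2\leq2\cdot4^{-k}$. Any potential satisfies $\|f\|_\infty\leq M\cR$. So for $y\in W\setminus(I\cup O)$, by \eqref{pot} and \eqref{flow},
\[
\partial_{h_y}\cR^{-1}=\cR^{-2}m_y\alpha_y(f)\leq2M^2.
\]
Therefore $\cR_h^{-1}\geq c_0R^{-2}2^{-4\eps(k+1)}-4^{1-k}M^2$. Choose $k$ with $4^{1-k}M^2\leq c_0/(4R^2)$. Then choose $\delta_0$ so that $4\eps\leq2-p$ and $4\eps(k+1)\leq1$.
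\end{proof}

Next we lower the field on $I$ itself. Given any $h\in\cH_\vartheta$ and $0<\kappa\leq1$, let
\[
h(\kappa)=\max\{h,\kappa1_I\},\qquad I_\kappa=\{y\in I:h_y<\kappa\}.
\]
Note that $h(\kappa)=h$ for $\kappa\leq\vartheta$. In the field $h(\kappa)$, with $f$ the potential, define
\[
\pi_x=\sum_{y\in I_\kappa}P(x,y),\qquad Q(\kappa)=\nu(Pf)=\cR_{h(\kappa)}-\sum_{x\in I}\frac{\nu_x^2}{w_x}.
\]

\begin{Prop}\label{probe}
Let $Q_1=4R^2/c_0$ and $C_1=8+2M^2Q_1$. For the gas assume $M=1$. If $\delta\leq\delta_0$ and $C_1\eps\leq\frac12$, then for all $\kappa\in(0,1]$ and $x\in I$,
\[
Q(\kappa)\leq Q_1\kappa^{-C_1\eps},\qquad \pi_x\leq C_1\sqrt\kappa .
\]
\end{Prop}

\begin{proof}
We have $w\geq\kappa/2$ on $I$ and $w\leq2\kappa$ on $I_\kappa$. Also $\sum_{x\in I}Pf(x)=MQ$. So \eqref{pot} gives $f\geq1/(2M\kappa)$ on $I_\kappa$, and
\begin{equation}\label{pi}
\pi_x\leq2M\kappa\,Pf(x),\qquad \|f\|_\infty\leq\frac2{M\kappa}+MQ .
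\end{equation}
For $x\in I$ let $\theta_x=\kappa\partial_\kappa\log m_x$. Then $\theta_x\geq-\eps\pi_x$. For the ferromagnet this follows from Lemma \ref{net}$(ii)$. For the gas $I=\{x\}$, and $\partial_{h_x}m_x\geq0$ because $\log Z$ is convex in $h_x$.

Differentiate the last expression for $Q$, using \eqref{pot} and \eqref{flow}. The terms $\sum_{I_\kappa}\nu_x^2/w_x$ cancel, and for all but finitely many $\kappa$ we find
\[
-\kappa Q'=\sum_{x\in I_\kappa}w_x\alpha_x(f)-\sum_{x\in I}\frac{\nu_x^2\theta_x}{w_x}.
\]
Since $\alpha_x(f)\leq\eps\|f\|_\infty Pf(x)$, the first sum is at most $\eps(4+2M^2\kappa Q)Q$. By \eqref{pi}, the second term contributes at most $4\eps Q$. Thus
\[
-\kappa Q'\leq\eps(8+2M^2\kappa Q)\,Q ,
\]
and $Q(1)\leq Q_1$ by Proposition \ref{res}. Let $\kappa$ decrease from $1$. As long as $\kappa Q\leq Q_1$, we have $-\kappa Q'\leq C_1\eps Q\leq Q/2$, so $\kappa Q$ decreases. Hence this condition persists, and the bound on $Q$ follows. Finally $\pi_x\leq2M^2\kappa Q\leq C_1\sqrt\kappa$.
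\end{proof}

\section{Thermodynamical states in the condensation regime}

\subsection{General scheme}

With $O\subset W\subset\Lambda$ as above, the quantity
\[
\mathfrak d(\vartheta)=\max\{1-m_x:\ x\in W,\ h\in\cH_\vartheta\}
\]
is continuous on $[0,1]$, because $\Lambda$ is finite. Condition \eqref{good} says that $\mathfrak d(\vartheta)\leq\delta$. The intermediate value theorem gives the following.

\begin{Lemma}\label{cont}
Suppose that $\mathfrak d(1)\leq\delta$, and that $\mathfrak d(\vartheta)\leq\delta$ implies $\mathfrak d(\vartheta)\leq\delta/2$ for each $\vartheta>0$. Then $m_x\geq1-\delta$ on $W$ in the field $h=1_O$.
\end{Lemma}

\subsection{The Bose gas}

\begin{Prop}\label{finite}
Given $D$, $q>2$, $R$ and $0<\delta<1$, there is $K$ with the following property. Assume \eqref{regime}. Let $\emptyset\neq O\subset W\subset\Lambda$ be such that $\|f\|_\infty\leq R\|\nabla f\|_q$ for all $f$ on $W$ vanishing on $O$. Then $m_x\geq1-\delta$ on $W$ in the field $h=1_O$.
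\end{Prop}

\begin{proof}
The hypothesis implies that every vertex of $W$ is joined to $O$ in $W$, and that \eqref{source} holds with $M=1$ and $I=\{x\}$ for each $x\in W\setminus O$. We may assume $\delta$ so small that Proposition \ref{probe} applies. Choose $\kappa_0$ with $2C_1\sqrt{\kappa_0}\leq\delta/4$. By Lemma \ref{local}, choose $K\geq(D+3)/\delta$ so that $h_x\geq\kappa_0$ implies $m_x\geq1-\delta/4$. In particular $\mathfrak d(1)\leq\delta$.

Suppose that $\mathfrak d(\vartheta)\leq\delta$ with $\vartheta>0$, and let $h\in\cH_\vartheta$. If $x\in O$, then $m_x\geq1-\delta/4$. If $x\in W\setminus O$, take $I=\{x\}$. By Lemma \ref{net}$(ii)$ and Proposition \ref{probe}, $|\kappa\partial_\kappa\log m_x|\leq\pi_x\leq C_1\sqrt\kappa$. Hence
\[
m_x(h)\geq e^{-2C_1\sqrt{\kappa_0}}\,m_x(h(\kappa_0))\geq1-\delta/2 .
\]
Now apply Lemma \ref{cont}.
\end{proof}

\begin{Thm}\label{bose}
Given $D$, $q>2$, $R$ and $0<\delta<1$, there is $K$ such that the following hold for all $U,\beta>0$ and $\mu$ with
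\[
\mu\geq K,\qquad \rho=\mu/U\geq K(U+\beta^{-1}).
\]

$(i)$ If $X$ contains a $(q,R)$-transient subgraph $W$, the gas has a locally normal equilibrium state $\omega$ such that, for all $x,y\in W$,
\[
\omega(n_x)\leq(1+\delta)\rho,\qquad \omega(a_x)\geq(1-\delta)\sqrt\rho,\qquad \omega(a_x^*a_y)\geq(1-\delta)^2\rho .
\]

$(ii)$ Let $\Lambda$ be a finite connected graph with degrees at most $D$. Let $W\subset\Lambda$ satisfy $\max f-\min f\leq R\|\nabla f\|_q$ for all $f$ on $W$. In the Gibbs state of $H_0$, without any field, the mode $a_W=|W|^{-1/2}\sum_{x\in W}a_x$ has occupation
\[
\av{a_W^*a_W}\geq(1-\delta)\beta^{-1}|W|-\tfrac12 .
\]
\end{Thm}

\begin{proof}
$(i)$ Adding edges preserves the hypothesis, so we may take $W$ induced. Let $\Lambda_n\uparrow X$. A function on $W\cap\Lambda_n$ which vanishes on $O=W\cap\partial\Lambda_n$ extends by zero to $W$ with the same gradient norm. In particular $O\neq\emptyset$ as soon as $\Lambda_n$ meets $W$. Apply Proposition \ref{finite}, \eqref{upper} and $\Delta_0\geq0$, and pass to a limit point.

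$(ii)$ Let $o,x\in W$. Proposition \ref{finite} with $O=\{o\}$ gives $m_x\geq1-\delta$. By Lemma \ref{ray}$(i)$, $m_x^+$ does not decrease as $z_o^-\to\infty$. In this limit $H=H_0-\rho\psi_o^*$. By conservation of the particle number, $Z$ is then the unperturbed partition function, and only the first order of the Dyson series contributes to $m_x^+$. So, in the Gibbs state of $H_0$,
\[
\int_0^\beta\av{a_o^*(s)a_x}\,ds\geq1-\delta .
\]
Sum over $o,x\in W$. The function $s\mapsto\av{a_W^*(s)a_W}$ is convex, with values $\av{a_W^*a_W}$ at $0$ and $\av{a_W^*a_W}+1$ at $\beta$. Hence $(1-\delta)|W|\leq\beta(\av{a_W^*a_W}+\frac12)$.
\end{proof}

\begin{Rem}
By the Poincar\'e--Sobolev inequality, $(ii)$ applies to cubes and tori of dimension $d\geq3$, with $2<q<d$ and $R$ independent of the side. It gives condensation in the sense of Penrose and Onsager, although the constant $\beta^{-1}$ is not expected to be sharp. Our method does not reach the endpoint $q=2$, nor densities outside \eqref{regime}.
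\end{Rem}

\subsection{The ferromagnet}

Here Lemma \ref{local} is not available. We replace it by the fact that dilute spin waves move almost freely. Take $W=\Lambda$ and $z=\mathbf 1$, and put
\[
T_x=\tfrac12(1-S_x^1/S),\qquad B_x=(S_x^2+iS_x^3)/\ell,\qquad G_s(x,y)=\av{B_x^*(s)B_y}.
\]
Thus $1-m_x=2\av{T_x}$. The rotation $(S^1,S^2,S^3)\mapsto(-S^3,S^1,-S^2)$ sends $T_x$ to $n_x/\ell$ and $B_x$ to $S_x^-/\ell$. Up to a constant, it sends $H$ to $H_0+\sum_xh_xn_x$. So in a suitable basis $B_x$, $T_x$, $1-T_x$ and $e^{-sH}$ have nonnegative entries. The matrix $G_s$ is symmetric and positive semidefinite, with nonnegative entries. Moreover
\begin{equation}\label{BT}
T_x/\ell\leq B_x^*B_x\leq T_x,\qquad B_xB_x^*\leq1 .
\end{equation}
Let $Lf(x)=\sum_{y\sim x}(f(x)-f(y))$ be the Laplacian of $\Lambda$, and set $\tau=1/(64D\ell\delta)$.

\begin{Lemma}\label{wave}
Suppose that $m_y\geq1-\delta$ for all $y\in\Lambda$, with $0<\delta\leq\frac12$. If $\beta$ is large enough, depending on $D,\ell,\delta$, then for every $x$
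\[
\av{T_x}\leq\ell\,(p,G_\tau p)+\delta/8,\qquad\text{where }p=e^{-\tau L/2}1_{\{x\}} .
\]
\end{Lemma}

\begin{proof}
The function $s\mapsto G_s(y,y)$ is log-convex. By \eqref{BT} it is at most $(\delta/2)^{1-s/\beta}$. So for large $\beta$ all entries of $G_s$, $0\leq s\leq\tau$, are at most $\delta$.

Let $x'\sim x$, and put $\Xi=\av{(T_{x'}B_x^*)(s)B_y}$, $\Xi'=G_s(x,y)-\Xi\geq0$ and $\lambda=\av{T_{x'}}\leq\delta/2$. In the rotated frame, apply Proposition \ref{LY} to $\cO_1=\mathcal C_{x'}(u,v)(1+u'B_x^*)$ and $\cO_2=v'+B_y$. Only number conserving terms survive, so
\[
u'v'G_0(x,x')+u(v'\lambda+u'\Xi)+v\big(v'(1-\lambda)+u'\Xi'\big)+uv\,G_s(x',y)
\]
is stable. By (S2), the quadratic form
\[
(v'\lambda+u'\Xi)\big(v'(1-\lambda)+u'\Xi'\big)-u'v'G_0(x,x')G_s(x',y)
\]
is nonnegative. Its discriminant gives
\[
\big(\sqrt{(1-\lambda)\Xi}-\sqrt{\lambda\Xi'}\big)^2\leq G_0(x,x')G_s(x',y)\leq\delta^2 ,
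\]
whence $\Xi\leq4\delta^2$. This holds for arbitrary $x,y$. Now
\[
[H,B_x^*]=h_xB_x^*+\sum_{x'\sim x}\big((1-2T_{x'})B_x^*-(1-2T_x)B_{x'}^*\big).
\]
So $\partial_sG_s\geq LG_s-8D\delta^2$ entrywise, and by symmetry also $\partial_sG_s\geq G_sL-8D\delta^2$. Since $e^{-sL/2}$ is stochastic, every entry of $e^{-sL/2}G_se^{-sL/2}$ has derivative at least $-8D\delta^2$. Hence $G_0(x,x)\leq(p,G_\tau p)+8D\tau\delta^2$, and we conclude by \eqref{BT}.
\end{proof}

\begin{Thm}\label{ferro}
Let $X$ have isoperimetric dimension at least $d$ for some $d>2$. For every spin $S$ and every $\delta>0$ there is $\beta_0$ such that, for all $\beta\geq\beta_0$, the ferromagnet has an equilibrium state with $\omega(S_x^1)\geq(1-\delta)S$ for all $x\in X$.
\end{Thm}

\begin{proof}
Let $\Lambda\subset X$ be finite and connected, $W=\Lambda$ and $O=\partial\Lambda$. We check the hypotheses of Lemma \ref{cont}. We shall choose first an integer $M$ large, then $\delta$ small, and finally $\beta$ and $|\Lambda|$ large, independently of each other. By Proposition \ref{geom}$(i)$, condition \eqref{source} holds with $R=R_0M^{-1/q^*}$ for every $I\subset\Lambda\setminus O$ with $|I|\leq M$. So $Q_1\to0$ as $M\to\infty$.

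For $h\equiv1$, the operator $B=\sum_yB_y$ satisfies $[H,B]=-B$. Therefore
\[
(e^\beta-1)\,G_0(x,x)\leq(e^\beta-1)\av{B_x^*B}=\av{[B,B_x^*]}\leq1/\ell .
\]
By \eqref{BT}, $\mathfrak d(1)\leq2/(e^\beta-1)\leq\delta$.

Suppose now that $\mathfrak d(\vartheta)\leq\delta$ with $\vartheta>0$, and let $h\in\cH_\vartheta$. For $I\subset\Lambda$ with $|I|\leq M$, define
\[
\Gamma_I(s)=M^{-2}\sum_{x,y\in I}\Delta_s(x,y).
\]
We have $\psi_x=(S_x^1-iS_x^2)/S$, and $H$ is invariant under rotations about the first axis. So $\Gamma_I$ is the sum of the truncated autocorrelation functions of the self-adjoint operators $(MS)^{-1}\sum_IS_x^1$ and $(MS)^{-1}\sum_IS_x^2=M^{-1}\sum_I(B_x+B_x^*)$. Hence $\Gamma_I$ is nonnegative, convex and symmetric about $\beta/2$, and
\begin{equation}\label{GGamma}
M^{-2}(1_I,G_\tau1_I)\leq\Gamma_I(\tau).
\end{equation}
By Duhamel's formula, $\rho h_y\int_0^\beta\Delta_s(x,y)\,ds=-\partial m_x^-/\partial z_y^-\leq m_xP(x,y)$. For $\beta\geq2\tau$ we have $2\tau\Gamma_I(\tau)\leq\int_0^\beta\Gamma_I$. Using $\rho\geq\frac14$ and $m_x\leq1$, we get
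\begin{equation}\label{Gamma}
\Gamma_I(\tau)\leq\frac2{\tau M^2}\sum_{x,y\in I}\frac{P(x,y)}{h_y}.
\end{equation}
This holds for every field in $\cH_\vartheta$. If $I\subset O$, it gives $\Gamma_I(\tau)\leq2/(M\tau)$.

If $I$ is nonempty and disjoint from $O$, we pass through the fields $h(\kappa)$. For these, the potential satisfies $f(y)\geq\nu_y/w_y\geq1/(Mh_y(\kappa))$ on $I$. So \eqref{Gamma} gives $\Gamma_I(\tau)\leq2Q(\kappa)/\tau$ in the field $h(\kappa)$. By Lemma \ref{net}$(iii)$, the Schwarz inequality and Proposition \ref{probe},
\[
|\kappa\partial_\kappa\Gamma_I(\tau)|\leq2M^{-2}\sum_{x,y\in I}\sqrt{\Delta_\tau(x,y)\pi_x\pi_y}\leq2C_1\sqrt{\kappa\,\Gamma_I(\tau)} .
\]
So $\sqrt{\Gamma_I(\tau)}$ changes by at most $2C_1\delta$ between the fields $h(\delta^2)$ and $h$. Since $\eps\log(1/\delta)\to0$, we have $Q(\delta^2)\leq2Q_1$ for small $\delta$. Thus, in the field $h$,
\[
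\Gamma_I(\tau)\leq8Q_1/\tau+8C_1^2\delta^2 .
\]

Split an arbitrary $I$ with $|I|\leq M$ into $I\cap O$ and $I\setminus O$. By \eqref{GGamma} and the positivity of $G_\tau$,
\begin{equation}\label{sets}
M^{-2}(1_I,G_\tau1_I)\leq64D\ell\,\Big(\frac4M+16Q_1\Big)\,\delta+16C_1^2\delta^2\leq\frac\delta{16\ell},
\end{equation}
provided $M$ is large and then $\delta$ is small.

Fix $x$, and let $p$ be the probability vector of Lemma \ref{wave}. We claim that $\max p<\eta:=1/(16\ell M^2)$. Otherwise, take a connected set of $2/\eta$ vertices containing a maximum point of $p$. It also contains a point where $p\leq\eta/2$, and so $\|\nabla p\|_2^2\geq\eta^3/8$. But $\|\nabla p\|_2^2\leq\|Le^{-\tau L}\|\leq1/\tau$, which is a contradiction for small $\delta$.

Draw $M$ independent vertices with law $p$. Their empirical measure has mean $p$, and two of them coincide with probability at most $M^2\eta$. The quadratic form $G_\tau$ is convex, and its entries are at most $\delta$. By Jensen's inequality and \eqref{sets},
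\[
(p,G_\tau p)\leq\frac{\delta}{16\ell}+M^2\eta\,\delta=\frac\delta{8\ell}.
\]
Lemma \ref{wave} now gives $\av{T_x}\leq\delta/4$, that is $\mathfrak d(\vartheta)\leq\delta/2$. Apply Lemma \ref{cont} and let $\Lambda\uparrow X$.
\end{proof}

\subsection{Conclusion}

\begin{Thm}\label{main}
For an infinite, connected, locally finite, quasi-transitive graph $X$, the following are equivalent.
\begin{itemize}
\item[$(i)$] $X$ is transient.
\item[$(ii)$] For all $U,\beta>0$, the Bose gas condenses for all sufficiently large $\mu$.
\item[$(iii)$] The Bose gas condenses for some $U,\beta>0$ and $\mu\in\mathbb R$.
\item[$(iv)$] For every spin, the ferromagnet is magnetized for all sufficiently large $\beta$.
\item[$(v)$] The ferromagnet is magnetized for some spin and some $\beta<\infty$.
\end{itemize}
\end{Thm}

\begin{proof}
By Proposition \ref{geom} and Theorems \ref{bose} and \ref{ferro}, $(i)$ implies $(ii)$ and $(iv)$. These imply $(iii)$ and $(v)$ respectively. Each of the latter implies $(i)$ by Theorem \ref{rec}.
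\end{proof}

We finally return to the networks of \cite{BCRSV,FGI}. The comb $X_1\dashv X_2$ is obtained by attaching a copy of the rooted graph $X_2$ to each vertex of $X_1$.

\begin{Cor}
Let $X_1,X_2$ be graphs as in Theorem \ref{main}, and let $U,\beta>0$. The Bose gas on $X_1\dashv X_2$ condenses for large $\mu$ if and only if $X_1$ or $X_2$ is transient. In particular, it condenses on $\bz^d\dashv\bz$ if and only if $d\geq3$.
\end{Cor}

\begin{proof}
Both graphs are subgraphs of the comb, so Theorem \ref{bose} gives sufficiency. If both are recurrent, the walk on the comb always returns to the base, and its steps along the base form the simple random walk on $X_1$. So the comb is recurrent, and Theorem \ref{rec} applies.
\end{proof}

\begin{Exmp}\label{adj}
In \cite{FGI} the adjacency operator $A$ is called transient if $(\|A\|-A)^{-1}$ has finite diagonal entries. This holds on the half-line $\mathbb N$, where the free gas has a state with a condensate \cite{FGI,Fi}. By Theorem \ref{rec}, there is no condensation on $\mathbb N$ for any $U>0$.

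Conversely, attach a complete graph on eight vertices to one point of $\bz^3$. Then $\|A\|\geq7$, while the essential spectrum of $A$ is $[-6,6]$. So $\|A\|$ is an eigenvalue with a positive eigenvector, and $A$ is not transient. Nevertheless the interacting gas condenses at high density, by Theorem \ref{bose}.
\end{Exmp}

\begin{thebibliography}{99}

\bibitem{ALSSY} Aizenman M., Lieb E. H., Seiringer R., Solovej J. P., Yngvason J. {\it Bose--Einstein quantum phase transition in an optical lattice model}, Phys. Rev. A {\bf 70} (2004), 023612.

\bibitem{As} Asano T. {\it Theorems on the partition functions of the Heisenberg ferromagnets}, J. Phys. Soc. Japan {\bf 29} (1970), 350--359.

\bibitem{BBL} Borcea J., Br\"and\'en P., Liggett T. M. {\it Negative dependence and the geometry of polynomials}, J. Amer. Math. Soc. {\bf 22} (2009), 521--567.

\bibitem{Br} Br\"and\'en P. {\it Polynomials with the half-plane property and matroid theory}, Adv. Math. {\bf 216} (2007), 302--320.

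\bibitem{BR} Bratteli O., Robinson D. W. {\it Operator algebras and quantum statistical mechanics II}, Springer, 1981.

\bibitem{BCRSV} Burioni R., Cassi D., Rasetti M., Sodano P., Vezzani A. {\it Bose--Einstein condensation on inhomogeneous complex networks}, J. Phys. B {\bf 34} (2001), 4697--4710.

\bibitem{BCV} Burioni R., Cassi D., Vezzani A. {\it Inverse Mermin--Wagner theorem for classical spin models on graphs}, Phys. Rev. E {\bf 60} (1999), 1500.

\bibitem{Ca} Cassi D. {\it Phase transitions and random walks on graphs: a generalization of the Mermin--Wagner theorem to disordered lattices, fractals, and other discrete structures}, Phys. Rev. Lett. {\bf 68} (1992), 3631--3634.

\bibitem{COSW} Choe Y.-B., Oxley J. G., Sokal A. D., Wagner D. G. {\it Homogeneous multivariate polynomials with the half-plane property}, Adv. Appl. Math. {\bf 32} (2004), 88--187.

\bibitem{DLS} Dyson F. J., Lieb E. H., Simon B. {\it Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. {\bf 18} (1978), 335--383.

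\bibitem{Fi} Fidaleo F. {\it Harmonic analysis on inhomogeneous amenable networks and the Bose--Einstein condensation}, arXiv:2104.02515.

\bibitem{FGI} Fidaleo F., Guido D., Isola T. {\it Bose Einstein condensation on inhomogeneous amenable graphs}, arXiv:0812.0274.

\bibitem{GS} Garban C., Spencer T. {\it Continuous symmetry breaking along the Nishimori line}, J. Math. Phys. {\bf 63} (2022), 093302.

\bibitem{Ga} G{\aa}rding L. {\it An inequality for hyperbolic polynomials}, J. Math. Mech. {\bf 8} (1959), 957--965.

\bibitem{HV} Helton J. W., Vinnikov V. {\it Linear matrix inequality representation of sets}, Comm. Pure Appl. Math. {\bf 60} (2007), 654--674.

\bibitem{HM} Hickey A., Maciejko J. {\it Magnetic long-range order at finite temperature in two-dimensional hyperbolic lattices}, arXiv:2606.27422.

\bibitem{LPR} Lewis A. S., Parrilo P. A., Ramana M. V. {\it The Lax conjecture is true}, Proc. Amer. Math. Soc. {\bf 133} (2005), 2495--2499.

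\bibitem{LS} Lieb E. H., Sokal A. D. {\it A general Lee--Yang theorem for one-component and multicomponent ferromagnets}, Comm. Math. Phys. {\bf 80} (1981), 153--179.

\bibitem{Ma} Matsui T. {\it BEC of free Bosons on networks}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. {\bf 9} (2006), 1--26.

\bibitem{MW} Merkl F., Wagner H. {\it Recurrent random walks and the absence of continuous symmetry breaking on graphs}, J. Stat. Phys. {\bf 75} (1994), 153--165.

\bibitem{O1} OpenAI, {\it Spontaneous magnetization in the quantum Heisenberg ferromagnet}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\it Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas}, preprint, 5 October 2026, github.com/openai/math.

\bibitem{SF} Suzuki M., Fisher M. E. {\it Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models}, J. Math. Phys. {\bf 12} (1971), 235--246.

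\bibitem{Wa} Wagner D. G. {\it Multivariate stable polynomials: theory and applications}, Bull. Amer. Math. Soc. {\bf 48} (2011), 53--84.

\bibitem{Wo} Woess W. {\it Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}
\end{document}
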